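\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{hypo}[thm]{Hypothesis}

\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Galois representations of global fields and lifts modulo $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, and let $F$ be a global field whose characteristic is not $p$. We construct
a continuous representation of the absolute Galois group of $F$ over $\F_p$ that has no lift over
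$\Z/p^2$, no matter how much additional ramification is allowed. This answers the lifting question of
Khare and Serre in the negative for every number field, including $\Q$, and every odd prime. We also show
that semisimple representations of global fields always lift modulo $p^2$.
\end{abstract}

\maketitle


\section{Introduction}
\label{s:intro}

Let $k$ be a finite field of characteristic $p$, let $W(k)$ be its ring of Witt vectors, and let
$W_2(k)=W(k)/p^2W(k)$. Suppose $F$ is a field with absolute Galois group $\Gamma_F$, and $V$ is a
continuous finite dimensional representation of $\Gamma_F$ over $k$. A basic question, which goes back to
Khare and Serre, is whether $V$ can always be lifted over $W_2(k)$. Representations of finite groups
often have no such lift. A lift of $V$, however, may factor through an arbitrarily large finite quotient of
$\Gamma_F$. When $F$ is a global field, this means in particular that one is free to introduce
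ramification at new places.

In \cite{khare}, Khare showed that a lift exists when $F$ is a number field and $\dim_kV=2$, and Serre
observed that the argument applies to every field. De Clercq and Florence \cite{dcf} obtained lifts for
$k=\F_2$ and $\dim_kV\le 4$. In \cite{boeckle}, B\"ockle proved that lifts exist in all dimensions when $F$
is a local field, and also when $F$ is a global field and the image of $\Gamma_F$ is large.
Khare and Larsen \cite{kl} treated three dimensional unipotent representations of local and global fields
containing suitable roots of unity. Adding ramification is also the basis of the methods by which
Ramakrishna \cite{rama} and Fakhruddin, Khare and Patrikis \cite{fkp1,fkp2} lift large classes of
irreducible and reducible representations of global fields to characteristic $0$.

The first negative answer is due to Merkurjev and Scavia. In \cite{ms1}, they found representations without
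a lift for odd $p$, with $F$ a rational function field in $p$ variables. In \cite{ms2}, they determined
the pairs $(\dim_kV,k)$ for which a lift exists over all fields. Their counterexamples are generic
Galois extensions, and the obstruction need not survive specialization. As far as we know, the question
has remained open for global fields, which is the setting in which it arose. Our goal is to answer it in
this setting for all odd primes.

We prove the following theorem. The representation on which it rests is described explicitly in
Definition \ref{def:V} and Theorem \ref{thm:detail}.

\begin{thm}
\label{thm:main}
Suppose $p$ is an odd prime and $F$ is a global field whose characteristic is not $p$. There exists a
continuous finite dimensional representation $U$ of $\Gamma_F$ over $\F_p$, with metabelian image, that
has the following properties.
\begin{enumerate}
\item[(i)] The restriction of $U$ to every decomposition group is a permutation representation. In
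particular, each of these restrictions lifts over $\Z_p$.
\item[(ii)] There is no finite field $k$ of characteristic $p$ for which $k\otimes_{\F_p}U$ lifts over
$W_2(k)$.
\end{enumerate}
If $F=\Q$ and $p\ge 5$, one can take $U$ of dimension $4p^2(p-1)$.
\end{thm}

It follows that $p$ lies in the square of the maximal ideal of the versal deformation ring of $U$, for every
choice of the finite set of places at which ramification is allowed (see Corollary \ref{cor:versal}). We
also obtain, for odd $p$, the complete list of finitely generated fields over which all mod $p$
representations lift modulo $p^2$. These are the finite fields and the fields of characteristic $p$ (see
Corollary \ref{cor:fg}).

The next result shows that a representation as in Theorem \ref{thm:main} can never be irreducible. It
needs no assumption on $p$ or on the size of the image.

\begin{thm}
\label{thm:ss}
Suppose $F$ is a global field and $k$ is a finite field. Every continuous semisimple finite dimensional
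representation of $\Gamma_F$ over $k$ lifts over $W_2(k)$.
\end{thm}

We do not decide whether Theorem \ref{thm:main} holds for $p=2$, and we make no claim about lifts of $U$
over ramified extensions of $W(k)$.

Our construction resembles the method used by Bleher, LLosent and Schaefer \cite{bls} to find universal
deformation rings for tame blocks of finite groups. They first construct lifts over rings of the form
$k[t]/(t^n)$, and only afterwards pass to mixed characteristic. In the proof of \cite[Thm. 5.3(b)]{bls}, the
second step is carried out by regarding a lift over $k[t]/(t^2)$ as a representation over $k$ in its own
right, and using that this larger representation does not lift modulo $p^2$.

To prove Theorem \ref{thm:main}, we work with the group $G=\Z/q\times\Z/q$, where $q$ is a power
of $p$. We take a one-parameter family of the periodic modules introduced by Carlson \cite{carlson},
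restrict it to $k[t]/(t^n)$, and twist it by a character with values in $k[t]/(t^n)$. The resulting
$kG$-module $V$ does not lift modulo $p^2$, and the difficulty is to show that the obstruction does not
vanish on $\Gamma_F$. For this we continue the family to $k[t]/(t^{2n})$. This gives a self-extension of
$V$ that splits on every cyclic subgroup of $G$. We attach a trace to each of these splittings, and find
that it depends on the subgroup. We then let $\Gamma_F$ act through the Kummer extension generated by
$q$-th roots of $a$ and $1-a$, for a suitable element $a$. A lift of $V$, paired with the self-extension,
would produce a Brauer class with exactly one non-zero local invariant, contradicting the reciprocity law.
This last step is an explicit evaluation of the Poitou--Tate pairing.

Section \ref{s:prelim} recalls the obstruction class and the results from class field theory that we need.
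In Section \ref{s:ss}, we prove Theorem \ref{thm:ss}. In Section \ref{s:modules}, we construct the module
$V$ and compute the traces of the splittings (see Proposition \ref{prop:traces}). In Section
\ref{s:galois}, we turn $V$ into a Galois representation and prove Theorem \ref{thm:main} and its
corollaries.


\section{Preliminaries}
\label{s:prelim}

In this section, we fix our notation and collect some standard facts. We refer to \cite{mazur} for
deformations and to \cite{nsw} for Galois cohomology.

Let $k$ be a finite field of characteristic $p$, and let $\Gamma$ be a profinite group. All
representations are finite dimensional, and all representations and cochains are continuous. Suppose $V$ is
a representation of $\Gamma$ over $k$, given by $\rho:\Gamma\to\mathrm{GL}(V)$. We call $V$
\emph{liftable} if there is a free $W_2(k)$-module with a continuous linear action of $\Gamma$ whose
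reduction modulo $p$ is isomorphic to $V$. We write $\ad V$ for $\End_k(V)$ with the action
$x\cdot f=\rho(x)f\rho(x)^{-1}$. The trace form identifies $\ad V$ with its dual.

Choose a free $W_2(k)$-module $\widetilde V$ with $\widetilde V/p\widetilde V=V$, and a continuous map
$\tilde\rho:\Gamma\to\mathrm{GL}(\widetilde V)$ that reduces to $\rho$. The equation
$$\tilde\rho(x)\,\tilde\rho(y)\,\tilde\rho(xy)^{-1}=1+p\,o(x,y)$$
defines a $2$-cocycle $o$ with values in $\ad V$. Its class
$$\ob(V)\in\HH^2(\Gamma,\ad V)$$
is independent of the choices, and it is zero if and only if $V$ is liftable. It is compatible with
extension of $k$ and with pull-back along homomorphisms of profinite groups.

\begin{lemma}
\label{lem:formal}
Let $V,V_1,V_2$ be representations of $\Gamma$ over $k$, and let $\Gamma'$ be an open subgroup of
$\Gamma$.
\begin{enumerate}
\item[(a)] If $k'/k$ is a finite extension, then $k'\otimes_kV$ is liftable if and only if $V$ is.
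\item[(b)] The sum $V_1\oplus V_2$ is liftable if and only if both $V_1$ and $V_2$ are.
\item[(c)] If $[\Gamma:\Gamma']$ is prime to $p$, then $V$ is liftable if and only if its restriction to
$\Gamma'$ is.
\item[(d)] If a representation of $\Gamma'$ is not liftable, then neither is the representation of
$\Gamma$ induced from it.
\item[(e)] If $V$ is not liftable, then $V$ is not liftable when regarded as a representation over $\F_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\HH^2(\Gamma,\ad(k'\otimes_kV))=k'\otimes_k\HH^2(\Gamma,\ad V)$. For part (b), we
choose $\tilde\rho$ block diagonal. Then $\ob(V_1\oplus V_2)$ is the image of $(\ob(V_1),\ob(V_2))$ under
the split injection $\ad V_1\oplus\ad V_2\to\ad(V_1\oplus V_2)$. In part (c), restriction is injective on
$\HH^2(\Gamma,\ad V)$. A representation of $\Gamma'$ is a direct summand of the restriction of the
representation induced from it, so part (d) follows from part (b). Finally, $V$ is a direct summand of
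$k\otimes_{\F_p}V$, so part (e) follows from parts (a) and (b).
\end{proof}

Suppose now that $F$ is a global field whose characteristic is not $p$. For each place $v$, let $F_v$ be
the completion and let $\Gamma_v\subset\Gamma_F$ be a decomposition group. If $v$ is non-archimedean, we
also write $v$ for the normalized valuation, and $\mathrm{N}v$ for the order of the residue field. We
denote the group of $r$-th roots of unity by $\mu_r$. Assume that $\mu_p\subset F$, and identify $\mu_p$
with $\F_p$. We use the following three results.

\begin{enumerate}
\item[(R)] \emph{Reciprocity} \cite[Thm. 8.1.17]{nsw}. The local invariants of a Brauer class of $F$ add up
to zero. Since $\HH^2(\Gamma_F,k)=k\otimes_{\F_p}\mathrm{Br}(F)[p]$, no class in $\HH^2(\Gamma_F,k)$ has
non-zero restriction to $\Gamma_v$ for exactly one place $v$.
\item[(L)] \emph{Local duality} \cite[Thm. 7.2.6]{nsw}. Let $v$ be non-archimedean, and let $V$ be a
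representation of $\Gamma_v$ over $k$. A class $\xi\in\HH^2(\Gamma_v,\ad V)$ is zero if
$\tr(\xi f)\in\HH^2(\Gamma_v,k)$ is zero for all $f\in\End_{k\Gamma_v}(V)$.
\item[(PT)] \emph{Poitou--Tate duality} \cite[Thm. 8.6.7]{nsw}. Let $V$ be a representation of $\Gamma_F$
over $k$. The kernels of the maps $\HH^i(\Gamma_F,\ad V)\to\prod_v\HH^i(\Gamma_v,\ad V)$ for $i=1$ and
$i=2$ are finite and dual to each other.
\end{enumerate}
Only (R) is needed for Theorem \ref{thm:main}.


\section{Semisimple representations}
\label{s:ss}

We first deal with semisimple representations. The following local statement is due to B\"ockle
\cite{boeckle}. We include a short proof.

\begin{lemma}
\label{lem:local}
Let $F$ be a global field whose characteristic is not $p$, with $\mu_p\subset F$, and let $v$ be a place
of $F$. Every representation $V$ of $\Gamma_v$ over $k$ is liftable.
\end{lemma}

\begin{proof}
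If $v$ is archimedean, then $\Gamma_v$ has order at most $2$. Thus $V$ is a direct sum of one dimensional
modules and free modules, and these are liftable.

Let $v$ be non-archimedean. By parts (a) and (b) of Lemma \ref{lem:formal}, we may assume that $V$ is
absolutely indecomposable. Every endomorphism of $V$ is then the sum of a scalar and a nilpotent
endomorphism. By (L), it is enough to show that $\tr(\ob(V)f)=0$ when $f=1$ and when $f$ is nilpotent.

The class $\tr(\ob(V))$ is the obstruction to lifting $\det V$. It is zero, because $\det V$ has a
Teichm\"uller lift. If $f$ is nilpotent, choose a basis adapted to the filtration of $V$ by the submodules
$f^rV$. In this basis, $\rho$ is block triangular and $f$ is strictly block triangular. We may choose
$\tilde\rho$ block triangular. Then every $o(x,y)$ is block triangular, and $\tr(o(x,y)f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:ss}$]
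Let $V$ be a semisimple representation of $\Gamma_F$ over $k$. If $F$ has characteristic $p$, then
$\Gamma_F$ has $p$-cohomological dimension at most $1$, and $\ob(V)=0$. Otherwise, $V$ remains semisimple
on the normal subgroup $\Gamma_{F(\mu_p)}$, and after any finite extension of $k$. By Lemma
\ref{lem:formal}, we may therefore assume that $\mu_p\subset F$ and that $V$ is absolutely irreducible.

By Lemma \ref{lem:local}, $\ob(V)$ restricts to zero on every $\Gamma_v$. By (PT), it remains to show that
a $1$-cocycle $\alpha:\Gamma_F\to\ad V$ which is a coboundary on every $\Gamma_v$ is a coboundary. We use
the trace argument of Carayol \cite{carayol}.

Let $H$ be a finite quotient of $\Gamma_F$ through which $\rho$ and $\alpha$ factor. By Chebotarev's
theorem, $\alpha$ is a coboundary on every cyclic subgroup of $H$. Hence $\tr(\alpha(x)\rho(x))=0$ for all
$x\in H$. Let $d:kH\to\End_k(V)$ be the linear map with $d(x)=\alpha(x)\rho(x)$ for $x\in H$. Then
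$\tr\circ\, d=0$ and
$$d(yz)=d(y)\rho(z)+\rho(y)d(z)\qquad\mbox{for all $y,z\in kH$.}$$
If $\rho(y)=0$, it follows that $\tr(d(y)\rho(z))=0$ for all $z$. Since $\rho(kH)=\End_k(V)$, we get
$d(y)=0$. Thus $d$ induces a derivation of $\End_k(V)$. Every such derivation is inner, which means that
$\alpha$ is a coboundary.
\end{proof}


\section{Modules that are free over every cyclic subgroup}
\label{s:modules}

In this section, we only consider representations of a finite group. We work in the following setting.

\begin{hypo}
\label{hyp:group}
Let $p$ be an odd prime, let $q=p^m>3$, and let $n=q/p+1$. Let $k=\F_{p^2}$, and fix
$\lambda\in k-\F_p$. Let $G=\langle\sigma\rangle\times\langle\tau\rangle$, where $\sigma$ and $\tau$ both
have order $q$.
\end{hypo}

The assumptions on $p$ and $q$ ensure that
\begin{equation}
\label{eq:room}
2n\le q.
\end{equation}
Indeed, $2n\le 4q/p<q$ if $p\ge 5$, and $2n=2q/3+2\le q$ if $p=3$ and $q\ge 9$.

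We write each $g\in G$ as $g=\sigma^{i(g)}\tau^{j(g)}$ with integers $0\le i(g),j(g)<q$, and we define
$$c(g,h)=\frac{i(g)+i(h)-i(gh)}{q}\in\{0,1\},\qquad \varphi(g)=i(g)+j(g)\,T\in\Z[T].$$
We regard $c$ as a $2$-cocycle of $G$ with values in $\F_p$. Its class is the pull-back, along
$i:G\to\Z/q$, of the class of the extension $0\to\Z/p\to\Z/pq\to\Z/q\to 0$.

Let $G$ act on $\Q[T]\oplus\Q[T]G$ trivially on the first summand and by left multiplication on the second.
Put
$$w=(1,0),\qquad e_h=(\varphi(h)/q,\;h-1)\quad\mbox{for $h\in G$,}$$
so that $e_1=0$. Let $L$ be the free $\Z[T]$-module of rank $q^2$ with basis
$$\mathcal{B}=\{w\}\cup\{e_h\;|\;h\neq 1\}.$$
We have $gw=w$ and
$$g\,e_h=e_{gh}-e_g+\frac{\varphi(g)+\varphi(h)-\varphi(gh)}{q}\,w .$$
The last coefficient lies in $\Z[T]$, so $L$ is stable under $G$. It is an extension of the augmentation
ideal of $\Z[T]G$ by the trivial module. Up to a syzygy shift, it is an integral form of a pencil of
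Carlson's modules \cite{carlson}, but we will only use the formulas above.

\begin{dfn}
\label{def:V}
Assume Hypothesis \ref{hyp:group}. Let $\Lambda=k[t]/(t^{2n})$, viewed as a $\Z[T]$-algebra by sending $T$
to $\lambda+t$. By (\ref{eq:room}), we have $(1+t)^q=1$ in $\Lambda$. Hence
$\chi(g)=(1+t)^{i(g)}$ defines a homomorphism $\chi:G\to\Lambda^\times$.
\begin{enumerate}
\item[(a)] Let $V'=\Lambda\otimes_{\Z[T]}L$, where $g\in G$ acts as $\chi(g)\otimes g$.
\item[(b)] Let $V=V'/t^nV'$, regarded as a $kG$-module of dimension $nq^2$.
\item[(c)] Let $N\in\End_{kG}(V)$ be multiplication by $t^{n-1}$.
\end{enumerate}
\end{dfn}

We begin by computing the obstruction class of $V$.

\begin{lemma}
\label{lem:ob}
Assume Hypothesis $\ref{hyp:group}$. There exists $u\in\F_p^\times$ such that
$\ob(V)\in\HH^2(G,\ad V)$ is represented by the cocycle $(g,h)\mapsto u\,c(g,h)\,N$.
\end{lemma}

\begin{proof}
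Choose $\tilde\lambda\in W_2(k)$ reducing to $\lambda$, and view $W_2(k)[t]/(t^n)$ as a $\Z[T]$-algebra by
sending $T$ to $\tilde\lambda+t$. Let
$$\widetilde V=W_2(k)[t]/(t^n)\otimes_{\Z[T]}L,\qquad \tilde\rho(g)=(1+t)^{i(g)}\otimes g.$$
Then $\tilde\rho$ reduces to the action of $G$ on $V$, and
$\tilde\rho(g)\tilde\rho(h)\tilde\rho(gh)^{-1}$ is multiplication by $(1+t)^{q\,c(g,h)}$.

For $0<r\le q$, we have $\mathrm{ord}_p\binom{q}{r}=m-\mathrm{ord}_p(r)$. This is at least $2$ if
$r<q/p$, and it equals $1$ if $r=q/p=n-1$. Therefore $(1+t)^q=1+p\,u\,t^{n-1}$ in $W_2(k)[t]/(t^n)$ for
some $u\in\F_p^\times$, which proves the lemma.
\end{proof}

Next we show that $V'$ is free over $\Lambda C$ for each cyclic subgroup $C$ of order $q$, keeping track
of the determinant of a basis. We use the same notation for the elements of $\mathcal{B}$ and their images
in $V'$.

\begin{lemma}
\label{lem:free}
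Assume Hypothesis $\ref{hyp:group}$, and let $g\in G$ have order $q$. Then $V'$ has a $\Lambda$-basis
$\mathcal{B}_g$ that is permuted freely by $\langle g\rangle$ and whose determinant with respect to
$\mathcal{B}$ is
$$\pm\left(i(g)+j(g)\lambda+j(g)\,t\right).$$
\end{lemma}

\begin{proof}
Let $1,r_1,\ldots,r_{q-1}$ be representatives of the cosets of $\langle g\rangle$ in $G$. Consider the
$q^2$ elements
\begin{equation}
\label{eq:orbit}
g^\nu e_g,\qquad g^\nu e_{r_l}\qquad (0\le\nu<q,\;\; 1\le l<q)
\end{equation}
of $L$. Their determinant with respect to $\mathcal{B}$ does not change if we replace $g^{q-1}e_g$ by
$$\sum_{\nu=0}^{q-1}g^\nu e_g=\varphi(g)\,w.$$
The images of the other elements in the augmentation ideal $L/\Z[T]w$ are the differences
$g^{\nu+1}-g^\nu$ for $0\le\nu\le q-2$, together with all $g^\nu r_l-g^\nu$. These correspond to the edges
of a tree with vertex set $G$, so they form a $\Z$-basis of the augmentation ideal of $\Z G$. Hence the
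determinant of the elements (\ref{eq:orbit}) is $\pm\varphi(g)$.

Let $\mathcal{B}_g$ be given by the same expressions (\ref{eq:orbit}), using the action of $G$ on $V'$.
The twist by $\chi$ multiplies the determinant by $\chi(g)^{q\cdot q(q-1)/2}=1$. So the determinant of
$\mathcal{B}_g$ is the image of $\pm\varphi(g)$ in $\Lambda$, as claimed. Since $g$ has order $q$, the
integers $i(g)$ and $j(g)$ are not both divisible by $p$. Since $\lambda\notin\F_p$, it follows that
$i(g)+j(g)\lambda\neq 0$. Thus the determinant is a unit, and $\mathcal{B}_g$ is a basis.
\end{proof}

Multiplication by $t^n$ induces an injective map $\iota:V\to V'$, and we obtain an exact sequence of
$kG$-modules
\begin{equation}
\label{eq:ses}
0\to V\xrightarrow{\;\iota\;}V'\to V\to 0.
\end{equation}
The next proposition describes how it splits on cyclic subgroups. The computation in part (b) is an
elementary instance of Tate's description of residues as traces \cite{tate}.

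\begin{prop}
\label{prop:traces}
Assume Hypothesis $\ref{hyp:group}$. There exist a $1$-cocycle $\alpha:G\to\ad V$ and, for each $g\in G$
of order $q$, an element $f_g\in\ad V$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\alpha(x)=x\cdot f_g-f_g$ for all $x\in\langle g\rangle$.
\item[(b)] We have $\tr(Nf_g)=j(g)/(i(g)+j(g)\lambda)$. In particular, $\tr(Nf_\sigma)=0$ and
$\tr(Nf_{\sigma\tau})\neq 0$.
\item[(c)] We have $\tr(N\alpha(x))=0$ for all $x\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
Every $\Lambda$-basis of $V'$ determines a $k$-linear section of $V'\to V$. For each basis element $b$ and
each $0\le r<n$, this section sends the class of $t^rb$ to $t^rb$. Let $s$ be the section determined by
$\mathcal{B}$, and let $s_g$ be the section determined by $\mathcal{B}_g$. The difference of two sections
takes values in $\iota(V)$, so we can define $\alpha(x)$ and $f_g$ by
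$$s-xsx^{-1}=\iota\circ\alpha(x),\qquad s_g-s=\iota\circ f_g.$$
Then $\alpha$ is a $1$-cocycle. If $x\in\langle g\rangle$, then $x$ permutes $\mathcal{B}_g$, so that
$xs_gx^{-1}=s_g$. Hence
$$\iota\circ(x\cdot f_g-f_g)=(s_g-xsx^{-1})-(s_g-s)=\iota\circ\alpha(x),$$
which proves part (a).

To prove part (b), we use $\mathcal{B}$ to identify $V'$ with $\Lambda^{q^2}$. Let
$P=P_0+P_1t+\cdots$ be the matrix whose columns are the elements of $\mathcal{B}_g$, where each $P_r$ has
entries in $k$. Let $y\in k^{q^2}$. In $V$, we have $t^{n-1}y=t^{n-1}PP_0^{-1}y$. The right hand side
is a $k$-linear combination of the elements $t^{n-1}b$ with $b\in\mathcal{B}_g$. Therefore, in $V'$,
$$s_g(t^{n-1}y)=t^{n-1}PP_0^{-1}y\equiv t^{n-1}y+t^nP_1P_0^{-1}y\pmod{t^{n+1}V'}.$$
Since $s(t^{n-1}y)=t^{n-1}y$, we obtain
$$f_g(t^{n-1}y)\equiv P_1P_0^{-1}y\pmod{tV}.$$
In other words, $f_gN$ is zero on $tV$ and induces $P_1P_0^{-1}$ on $V/tV$. Hence
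$\tr(Nf_g)=\tr(P_1P_0^{-1})$. On the other hand,
$$\det P\equiv\det P_0\cdot\left(1+\tr(P_1P_0^{-1})\,t\right)\pmod{t^2}.$$
Comparing this with Lemma \ref{lem:free} gives part (b).

Every $x\in G$ lies in a cyclic subgroup $\langle g\rangle$ of order $q$. Since $N$ commutes with the action
of $x$, we have $\tr(N(x\cdot f_g))=\tr(Nf_g)$. Thus part (c) follows from part (a).
\end{proof}


\section{Galois representations that do not lift}
\label{s:galois}

In this section, we let a Galois group act on the module $V$ from Definition \ref{def:V}, and we prove
Theorem \ref{thm:main}.

\begin{hypo}
\label{hyp:field}
Assume Hypothesis \ref{hyp:group}. Let $F$ be a global field whose characteristic is not $p$, with
$\mu_q\subset F$. Suppose $v_0$ is a non-archimedean place of $F$ not dividing $p$, and $a$ is an element
of $F$, such that
\begin{enumerate}
\item[(i)] $\mathrm{N}v_0\not\equiv 1\pmod{pq}$;
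\item[(ii)] $v_0(a)=-1$, and $v(a)\ge 0$ for all other non-archimedean places $v$;
\item[(iii)] $1-a$ is a $q$-th power in $F_v$ for all places $v$ dividing $p$.
\end{enumerate}
\end{hypo}

Condition (iii) is empty if $F$ is a function field.

\begin{lemma}
\label{lem:exists}
Assume Hypothesis $\ref{hyp:group}$. Let $F$ be a global field whose characteristic is not $p$, such that
$\mu_q\subset F$ and $\mu_{pq}\not\subset F$. Then there exist $v_0$ and $a$ as in Hypothesis
$\ref{hyp:field}$.
\end{lemma}

\begin{proof}
By Chebotarev's theorem, infinitely many non-archimedean places not dividing $p$ fail to split completely
in $F(\mu_{pq})$. These places satisfy (i).

Suppose $F$ is a number field with ring of integers $\mathcal{O}$. Let $v_0$ be one of these places, and
let $\mathfrak{q}$ be its prime ideal. Any $a\in p^{m+1}\mathfrak{q}^{-1}-p^{m+1}\mathcal{O}$ satisfies
(ii). Let $v$ divide $p$, and let $\mathcal{O}_v$ be the valuation ring of $F_v$. Since $p$ is odd, the
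logarithm is an isomorphism $1+p^r\mathcal{O}_v\to p^r\mathcal{O}_v$ for all $r\ge 1$. Hence
$1+p^{m+1}\mathcal{O}_v=(1+p\,\mathcal{O}_v)^q$, which gives (iii).

Suppose $F$ is a function field. Choose $v_0$ of degree greater than the genus of $F$. By the
Riemann--Roch theorem, there is a non-constant function $a$ whose divisor of poles is $v_0$. It satisfies
(ii).
\end{proof}

Assume Hypothesis \ref{hyp:field}, and fix an isomorphism $\mu_q\cong\Z/q$. For $b\in F^\times$, let
$\kappa_b:\Gamma_F\to\Z/q$ be the Kummer character, which describes the action on a $q$-th root of $b$. By
(ii), we have $a\neq 0,1$. Define
\begin{equation}
\label{eq:psi}
\psi:\Gamma_F\to G,\qquad \psi(x)=\sigma^{\kappa_a(x)}\,\tau^{\kappa_{1-a}(x)}.
\end{equation}
For each place $v$, let $c_v\in\HH^2(\Gamma_v,\F_p)$ be the class of the restriction of $\psi^*c$.

\begin{lemma}
\label{lem:places}
Assume Hypothesis $\ref{hyp:field}$.
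\begin{enumerate}
\item[(a)] We have $\psi(\Gamma_{v_0})\subseteq\langle\sigma\tau\rangle$ and $c_{v_0}\neq 0$.
\item[(b)] If $v\neq v_0$, then either $\psi(\Gamma_v)\subseteq\langle\sigma\rangle$, or
$\psi(\Gamma_v)$ is cyclic and $c_v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a non-archimedean place not dividing $p$, every principal unit is a $q$-th power by Hensel's lemma.
Since $q$ is odd, $-1$ is also a $q$-th power.

It follows that $(1-a)/a=-(1-a^{-1})$ is a $q$-th power in $F_{v_0}$. Thus $\kappa_a$ and $\kappa_{1-a}$
agree on $\Gamma_{v_0}$, and $\psi(\Gamma_{v_0})\subseteq\langle\sigma\tau\rangle$. Suppose that
$c_{v_0}=0$. Then the restriction of $\kappa_a$ to $\Gamma_{v_0}$ lifts to a homomorphism
$\Gamma_{v_0}\to\Z/pq$. Since $v_0(a)=-1$, the character $\kappa_a$ maps the inertia group onto $\Z/q$.
Hence the lift maps the inertia group onto $\Z/pq$, and $F_{v_0}$ has a totally and tamely ramified cyclic
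extension of degree $pq$. This forces $pq$ to divide $\mathrm{N}v_0-1$, contradicting (i). This proves
part (a).

Let $v\neq v_0$. If $v$ is archimedean, then it is complex, because $\mu_p\subset F$. In this case, and
also if $v$ divides $p$ or if $v(a)>0$, the element $1-a$ is a $q$-th power in $F_v$. So
$\psi(\Gamma_v)\subseteq\langle\sigma\rangle$.

In the remaining cases, $v$ is non-archimedean, $v$ does not divide $p$, and $v(a)=0$. If $v(1-a)>0$, then
$a$ is a $q$-th power in $F_v$. Hence $\psi(\Gamma_v)$ lies in $\langle\tau\rangle$, on which $c$ vanishes.
If $v(1-a)=0$, then $\psi$ is unramified at $v$, so its restriction to $\Gamma_v$ factors through
$\hat{\Z}$. Then $\psi(\Gamma_v)$ is cyclic, and $c_v=0$ because $\HH^2(\hat{\Z},\F_p)=0$.
\end{proof}

\begin{thm}
\label{thm:detail}
Assume Hypothesis $\ref{hyp:field}$. Let $\Gamma_F$ act on the module $V$ from Definition $\ref{def:V}$
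through the homomorphism $\psi$ in $(\ref{eq:psi})$.
\begin{enumerate}
\item[(a)] For every place $v$, the module $V$ is free over the group algebra of $\psi(\Gamma_v)$.
\item[(b)] The representation $V$ of $\Gamma_F$ has no lift over $W_2(k)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem:places}, every $\psi(\Gamma_v)$ is cyclic. We can therefore choose, for each place $v$,
an element $g_v\in G$ of order $q$ with $\psi(\Gamma_v)\subseteq\langle g_v\rangle$. We take
$g_{v_0}=\sigma\tau$. For $v\neq v_0$, we take $g_v=\sigma$ whenever
$\psi(\Gamma_v)\subseteq\langle\sigma\rangle$. Part (a) now follows from Lemma \ref{lem:free}.

To prove part (b), let $\alpha$ and $f_g$ be as in Proposition \ref{prop:traces}. We view $c$ and $\alpha$
as cocycles of $\Gamma_F$ by means of $\psi$, and we form cup products using composition in $\ad V$.
Suppose that $V$ is liftable. By Lemma \ref{lem:ob}, there is a $1$-cochain $\beta:\Gamma_F\to\ad V$ such
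that
$$\delta\beta(x,y)=c(x,y)\,N\qquad\mbox{for all $x,y\in\Gamma_F$.}$$
Define a $2$-cochain $\omega=\tr(\beta\cup\alpha)$ with values in $k$. Explicitly,
$$\omega(x,y)=\tr\bigl(\beta(x)\,(x\cdot\alpha(y))\bigr).$$
Since $\delta\alpha=0$, we have $\delta(\beta\cup\alpha)=\delta\beta\cup\alpha$. Using that $N$ commutes
with $\Gamma_F$, and then Proposition \ref{prop:traces}(c), we find
$$\delta\omega(x,y,z)=c(x,y)\tr\bigl(N\,(xy\cdot\alpha(z))\bigr)=c(x,y)\tr(N\alpha(z))=0.$$
Hence $\omega$ defines a class in $\HH^2(\Gamma_F,k)$.

We now compute its restriction $\omega_v\in\HH^2(\Gamma_v,k)$ for an arbitrary place $v$. Put
$f=f_{g_v}$. By Proposition \ref{prop:traces}(a), we have $\alpha=\delta f$ on $\Gamma_v$. Therefore
$$\delta(\beta\cup f)=\delta\beta\cup f-\beta\cup\alpha\qquad\mbox{on $\Gamma_v$.}$$
The trace of $(\delta\beta\cup f)(x,y)$ is $c(x,y)\tr(N\,(xy\cdot f))=c(x,y)\tr(Nf)$. Taking traces and
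passing to cohomology, we obtain
\begin{equation}
\label{eq:local}
\omega_v=\tr(Nf_{g_v})\;c_v .
\end{equation}
Note that (\ref{eq:local}) holds whether or not the lift is ramified at $v$.

Let $v\neq v_0$. By Lemma \ref{lem:places}(b), either $c_v=0$ or $g_v=\sigma$. Since $\tr(Nf_\sigma)=0$ by
Proposition \ref{prop:traces}(b), we have $\omega_v=0$ in both cases. On the other hand, Proposition
\ref{prop:traces}(b) and Lemma \ref{lem:places}(a) give
$$\omega_{v_0}=(1+\lambda)^{-1}\,c_{v_0}\neq 0.$$
This contradicts (R), and the proof of Theorem \ref{thm:detail} is complete.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Let $F_1=F(\mu_p)$ if $p\ge 5$, and let $F_1=F(\mu_9)$ if $p=3$. Let $q$ be the number of roots of unity of
$p$-power order in $F_1$. It is finite, and $q>3$. By Lemma \ref{lem:exists} and Theorem
\ref{thm:detail}, we obtain a representation $V$ of $\Gamma_{F_1}$ over $\F_{p^2}$ that is not liftable.
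Regard $V$ as a representation over $\F_p$, and let $U$ be the representation of $\Gamma_F$ induced from
it. Property (ii) follows from parts (e), (d) and (a) of Lemma \ref{lem:formal}.

By Theorem \ref{thm:detail}(a), the restriction of $V$ to each decomposition group of $F_1$ is a permutation
representation over $\F_p$. Mackey's formula then gives property (i). The restriction of $U$ to
$\Gamma_{F_1}$ is a direct sum of conjugates of $V$, so it has abelian image. Since $F_1/F$ is abelian, the
image of $\Gamma_F$ is metabelian. Finally,
$$\dim_{\F_p}U=2nq^2\,[F_1:F].$$
If $F=\Q$ and $p\ge 5$, then $q=p$ and $n=2$, so this dimension is $4p^2(p-1)$.
\end{proof}

\begin{example}
\label{ex:Q}
Let $p\ge 5$, and let $\ell$ be a prime that generates $(\Z/p^2)^\times$. Then $\ell$ is inert in
$\Q(\mu_p)$, and $\ell^{p-1}\not\equiv 1\pmod{p^2}$. So Hypothesis \ref{hyp:field} holds for $\Q(\mu_p)$
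with $q=p$, with $v_0$ the place above $\ell$, and with $a=p^2/\ell$. For $p=5$, we can take $\ell=2$.
This gives a representation $\Gamma_\Q\to\mathrm{GL}_{400}(\F_5)$ that has no lift to
$\mathrm{GL}_{400}(\Z/25)$. It factors through the Galois group of
$$\Q\left(\mu_5,\;\sqrt[5]{25/2},\;\sqrt[5]{23/2}\right),$$
and it is unramified at all primes other than $2$, $5$ and $23$.
\end{example}

We end with the two consequences mentioned in the introduction. For a finite set $S$ of places of $F$, let
$\Gamma_{F,S}$ be the Galois group of the maximal separable extension of $F$ that is unramified outside
$S$. If the characteristic of $F$ is not $p$, then every representation $U$ of $\Gamma_{F,S}$ over $\F_p$
has a versal deformation ring $R(\Gamma_{F,S},U)$ by \cite{mazur}.

\begin{cor}
\label{cor:versal}
Let $F$ and $U$ be as in Theorem $\ref{thm:main}$, and let $S$ be any finite set of places outside of which
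$U$ is unramified. If $\mathfrak{m}$ is the maximal ideal of $R(\Gamma_{F,S},U)$, then
$p\in\mathfrak{m}^2$.
\end{cor}

\begin{proof}
Suppose $p\notin\mathfrak{m}^2$. Choose an ideal $I$ with $\mathfrak{m}^2\subseteq I\subset\mathfrak{m}$
such that $I/\mathfrak{m}^2$ is a complement to the line spanned by $p$ in $\mathfrak{m}/\mathfrak{m}^2$.
Then $R(\Gamma_{F,S},U)/I\cong\Z/p^2$. Reducing the versal deformation modulo $I$ gives a lift of $U$ over
$\Z/p^2$, which contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{cor}
\label{cor:fg}
Suppose $p$ is an odd prime and $E$ is a field that is finitely generated over its prime field. Then all
representations of $\Gamma_E$ over $\F_p$ are liftable if and only if $E$ is finite or $E$ has
characteristic $p$.
\end{cor}

\begin{proof}
If $E$ is finite or has characteristic $p$, then $\Gamma_E$ has $p$-cohomological dimension at most $1$, so
all obstruction classes vanish.

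Otherwise, $E$ is a separably generated extension of a global field $K$ whose characteristic is not $p$.
One can take $K=\Q$ in characteristic $0$, and $K=\F_\ell(y)$ in characteristic $\ell$, where $y$ belongs
to a separating transcendence basis. Thus $E$ is the function field of a smooth $K$-variety. This variety
has a closed point whose residue field $F$ is separable over $K$. The completed local ring at this point is
isomorphic to $F[[y_1,\ldots,y_d]]$ as a $K$-algebra, so $E$ embeds over $K$ into
$E'=F((y_1))\cdots((y_d))$.

Let $U$ be a representation of $\Gamma_F$ as in Theorem \ref{thm:main}. For any field $M$ and any finite
$\Gamma_M$-module $A$ whose order is invertible in $M$, the inflation map
$\HH^2(\Gamma_M,A)\to\HH^2(\Gamma_{M((y))},A)$ is injective (see \cite[Part 1, Sect. 7]{gms}). Applying
this $d$ times, we see that $U$ is not liftable as a representation of $\Gamma_{E'}$. Hence it is not
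liftable as a representation of $\Gamma_{EF}$, where $EF$ is the compositum inside $E'$. Since $EF/E$ is
finite and separable, Lemma \ref{lem:formal}(d) gives a representation of $\Gamma_E$ that is not liftable.
\end{proof}


\end{document}
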